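# Discrete series of Hermitian groups and the stabilization of the boundary terms of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula, indexed by boundary components, for every discrete series character of a Hermitian group on every Cartan subgroup. From it we derive the archimedean identity needed to stabilize Frobenius–Hecke traces on the intersection cohomology of Shimura varieties. This identity was previously known for three families of groups. We then stabilize the boundary terms for every Shimura datum satisfying Kottwitz's standing hypotheses. Kottwitz's conjecture on intersection cohomology follows in all cases covered by Morel's fixed point formula.

## 1. Introduction

Let $(G,X)$ be a Shimura datum satisfying the hypotheses of [K90]:

$(*)$ $G_{\rm der}$ is simply connected, and the maximal $\mathbb R$-split torus in the centre of $G$ is $\mathbb Q$-split.

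Kottwitz conjectured [K90, (10.1)] that, at a good prime $p$,
$$\operatorname{tr}\big(\mathrm{Fr}_{p^r}\times f^p\mid IH^*\big)=\sum_H\iota(G,H)\,ST^H(f^H).\tag{1}$$
Here $IH^*$ is the intersection cohomology of the Baily–Borel compactification, $H$ runs over the elliptic endoscopic data, and $ST^H$ is the geometric side of the stable trace formula. A proof has two halves: a fixed point formula, and its stabilization.

**Previous results.** Kottwitz stabilized the contribution of the interior for every datum satisfying $(*)$. The fixed point formula for the interior is known in PEL types A and C [K92], and more generally in abelian type [KSZ].

For the boundary, Morel proved a fixed point formula in PEL types A and C, under a product condition on Levi subgroups [M1, Theorem 1.7.1]. The boundary terms have been stabilized for three families:

- unitary similitude groups of hermitian spaces over imaginary quadratic fields (Morel [M1]);
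- $\mathrm{GSp}_{2n}$ (Morel [M2]);
- $\mathrm{SO}(n,2)$ (Zhu [Z], who also proves the fixed point formula in this case).

The main obstacle is at the real place. One must evaluate sums of discrete series characters of endoscopic groups, weighted by transfer factors on non-elliptic tori. Sums of this kind motivated Kaletha's comparison of splitting invariants on different tori [Ka]. Morel and Zhu treat them by separate explicit computations. Zhu notes that even the correct form of the identities is not clear in advance, and asks for a conceptual treatment in general [Z, Introduction]. The identity without endoscopy is due to Goresky, Kottwitz and MacPherson [GKM]. The combinatorics of [GKM] and [M2] is unified in [EMR].

**New results.**

- **Theorem A** (§3) expresses each discrete series character of a Hermitian group in terms of the Hodge cocharacters of the boundary components. Other formulas for these characters are known [Sc], [He], [GKM, §6]. It is the indexing by boundary components that permits comparison with Frobenius.
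- **Theorem B** (§4) evaluates Kottwitz's endoscopic characters on every torus, and proves the archimedean comparison in general.
- **Theorem C** (§5) stabilizes the boundary terms for **every** Shimura datum satisfying $(*)$. This includes types $D^{\mathbb H}$, $E_6$ and $E_7$, and requires no product condition.
- **Corollary D** (§6) proves (1), for almost all $p$ and large $r$, in the full generality of Morel's fixed point formula. New cases include the similitude groups of hermitian forms over indefinite quaternion division algebras over $\mathbb Q$.

The proofs use no classification. The cone functions and the wall-crossing method come from [GKM], and composition of faces is used as in [EMR]. The use of Shelstad's identities to pass between individual and stable characters goes back to Herb. The global argument follows the plan of Kottwitz and Morel.

I do not prove new cases of the geometric fixed point formula. For a general datum, Theorem C reduces (1), for large $r$, to that formula.

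## 2. Boundary cocharacters

In §§2–4, $G$ is a connected reductive group over $\mathbb R$ with simply connected derived group. The set $X$ is a conjugacy class of homomorphisms $h$ satisfying Deligne's axioms on Hodge types and Cartan involutions. Put $\Gamma=\mathrm{Gal}(\mathbb C/\mathbb R)=\{1,\sigma\}$.

Fix a component $D$ of $X$. It is open in the compact dual $\check X$, and its stabilizer is $G^+=Z_G(\mathbb R)G_{\rm der}(\mathbb R)$. Membership in $G^+$ depends only on the image in $G/G_{\rm der}$, so it is invariant under stable conjugacy.

Let $T$ be a maximal torus, with complex Weyl group $W$. Let $M$ be the centralizer of its split part $A_T$, and let $\mathfrak a$ be the real Lie algebra of $A_T\cap G_{\rm der}$. The involution $w_T$ that is $-1$ on $\mathfrak a$ and $1$ on its orthogonal complement belongs to $W$, because $G$ has an elliptic maximal torus.

Let $\mathcal F(M)$ be the set of real parabolic subgroups $Q=M_QN_Q$ containing $M$. They correspond to the relatively open cones $\mathfrak a_Q^+$ into which the roots divide $\mathfrak a$. Write $\mathfrak a_Q$ for the span of $\mathfrak a_Q^+$. The chambers correspond to $\mathcal P(M)=\{P:M_P=M\}$.

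We identify the $T$-fixed points of $\check X$ with the set $W\mu\subset X_*(T)$ of conjugates of the Hodge cocharacter $\mu_h$. The tangent weights at $\nu$ are the roots with $\langle\alpha,\nu\rangle=1$. Call $\nu$ *$Q$-dominant* if $\langle\alpha,\nu\rangle\ge0$ for all roots $\alpha$ of $N_Q$. The $Q$-dominant elements of $W\mu$ form one $W_{M_Q}$-orbit. Let $Z_Q\subset\check X$ be the $M_Q(\mathbb C)$-orbit through them.

The orbit $N_Q(\mathbb C)Z_Q$ is open and dense. Its projection $nz\mapsto z$ onto $Z_Q$ is
$$r_Q(y)=\lim_{t\to\infty}\exp(-ta)\,y\qquad(a\in\mathfrak a_Q^+).$$
This orbit contains $D$, because $Q(\mathbb R)^0$ acts transitively on $D$. Put $F_Q=F_Q(D)=r_Q(D)$. This is an $M_Q(\mathbb R)^0$-orbit, a model of the boundary component attached to $Q$. For $P\subset Q$ we have $r_P(F_Q)=F_P$, since $N_Q\subset N_P$.

**Lemma 1.** *For $P\in\mathcal P(M)$, the set $F_P$ contains exactly one $T$-fixed point.*

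*Proof.* Write $M^{\rm ad}(\mathbb R)^0=\prod L_i$ as a product of simple groups. It acts transitively on $F_P$. A maximal compact subgroup of $M_{\rm der}(\mathbb R)^0$ fixes a point of $D$, hence a point of $F_P$. The stabilizer of the latter point thus contains a maximal compact subgroup $\prod K_i$.

Each proper $K_i$ is a maximal subgroup of $L_i$ and is its own normalizer. So the stabilizer is a product of groups $K_i$ and $L_i$, and $F_P$ is a product of some of the spaces $L_i/K_i$. The image of $T(\mathbb R)^0$ in $L_i$ is a compact Cartan subgroup, which has exactly one fixed point in $L_i/K_i$. ∎

Denote this point by $\mu_P=\mu_{P,D}\in W\mu$. It is $P$-dominant. For a root $\alpha$, write $\mathrm{SL}_2^\alpha$ for the corresponding subgroup.

**Lemma 2.**

(a) *If $P,P'$ are adjacent chambers and $\mu_P\ne\mu_{P'}$, their common wall is the kernel of a real root that is positive on $T(\mathbb R)\cap G^+$.*

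(b) *Let $\alpha$ be a real root, $c\in \mathrm{SL}_2^\alpha(\mathbb C)$ a Cayley transform, $T'=cTc^{-1}$, and $L\supset M$ the centralizer of $A_{T'}$. Let $Q\in\mathcal P(L)$, and let $\mu'_Q$ be the $T'$-fixed point of $F_Q$. Then the two members $P_\pm\subset Q$ of $\mathcal P(M)$ satisfy, with multiplicities,*
$$\{\mu_{P_+},\mu_{P_-}\}=\{c^{-1}\mu'_Q,\ s_\alpha c^{-1}\mu'_Q\}.$$

(c) *Every element of $W_M$ fixing $\mu_P$ has a representative in $M(\mathbb R)$.*

*Proof.* As in [Ka], we use commuting Cayley transforms. Write $w_T$ as a product of reflections in strongly orthogonal roots $\beta_1,\dots,\beta_k$ [Bo, VI, §1, Ex. 15]. These roots are real, and their coroots span $\mathfrak a$. The groups $\mathrm{SL}_2^{\beta_i}$ commute; call their product $J$. The Cayley transforms carry $T$ to an elliptic torus $T_e$, which has a unique fixed point $h\in D$.

The stabilizer of $h$ in $G(\mathbb R)$ is compact modulo the centre, so no $\mathrm{SL}_2^{\beta_i}$ fixes $h$. Hence $O=J(\mathbb C)h$ is $(\mathbb P^1)^k$. The torus $(\bigcap\ker\beta_i)^0$ lies in $T_e$ and centralizes $J$, so it fixes $O$ pointwise. In standard coordinates, therefore, $\gamma\in T$ multiplies the $i$-th coordinate by $\beta_i(\gamma)$, and the $T_e$-fixed points are $\{\pm\sqrt{-1}\}^k$.

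(a) The limit $r_P(h)$ is a point of $\{0,\infty\}^k$, determined by the signs of the $\beta_i$ on $\mathfrak a_P^+$. It is $T$-fixed, so it equals $\mu_P$. The wall in question is therefore some $\ker\beta_i$.

Let $\gamma\in T(\mathbb R)\cap G^+$. After multiplying by an element of $\exp\mathfrak a$, we may assume that all $\beta_i(\gamma)=\pm1$. Then $\gamma h\in D$ is $T_e$-fixed, so $\gamma h=h$ and all $\beta_i(\gamma)=1$.

(b) The orbit $\mathrm{SL}_2^\alpha(\mathbb C)\mu'_Q$ is a point or a projective line, fixed pointwise by $(\ker\alpha)^0$. Its $T$-fixed points are $c^{-1}\mu'_Q$ and $s_\alpha c^{-1}\mu'_Q$. They are also the limits of $\alpha^\vee(t)\mu'_Q$ as $t\to0,\infty$. Since $\exp\mathfrak a_Q$ acts trivially on $Z_Q$, these limits are $r_{P_\pm}(\mu'_Q)\in F_{P_\pm}$. Apply Lemma 1.

(c) The stabilizer is generated by the reflections $s_\alpha$ with $\alpha$ imaginary and $\langle\alpha,\mu_P\rangle=0$. Compact roots have real reflections, so assume that $\alpha$ is noncompact.

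The group $\mathrm{SL}_2^\alpha$ fixes $\mu_P\in O$. If it commuted with $J$, it would fix $h$, which is impossible. Thus some $\delta=\alpha+\beta_i$ is a root. Since $\alpha\perp\beta_i$, the integer $\langle\alpha,\delta^\vee\rangle$ lies strictly between $0$ and $2$, so it equals $1$.

Pass to the Cayley transform of $T$ on which $\alpha$ becomes real. There $\delta$ is also real. The element $\delta^\vee(-1)\in M(\mathbb R)$ centralizes $(\ker\alpha)^0$ and acts on $\mathrm{SL}_2^\alpha$ as conjugation by $\mathrm{diag}(1,-1)$. It therefore normalizes $T$ and induces $s_\alpha$. ∎

Define $\bar\mu_P\in\mathfrak a$ by $\alpha(\bar\mu_P)=\frac12\langle\alpha+\sigma\alpha,\mu_P\rangle$ for all roots $\alpha$. Let $P^\flat\in\mathcal F(M)$ be the parabolic whose cone contains $\bar\mu_P$. Put
$$\mathcal A(M)=\{P^\flat:P\in\mathcal P(M)\}.$$

**Lemma 3.** *Let $R=P^\flat$ and $P'\in\mathcal P(M)$. Then $\mu_P$ is $P'$-dominant if and only if $P'\subset R$. In that case $Z_{P'}=Z_R$, $F_{P'}=F_R$ and $\mu_{P'}=\mu_P$.*

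*Proof.* If $\mu_P$ is $P'$-dominant, then $\bar\mu_P$ is in the closure of $\mathfrak a_{P'}^+$, so $P'\subset R$. In particular $P\subset R$.

For a root $\alpha$ of $N_P\cap M_R$, the numbers $\langle\alpha,\mu_P\rangle$ and $\langle\sigma\alpha,\mu_P\rangle$ are nonnegative and have sum zero. Hence all roots of $M_R$ outside $M$ are orthogonal to $\mu_P$. It follows that $\mu_P$ is $P'$-dominant for every $P'\subset R$. The flag varieties $Z_{P'}\subset Z_R$ have the same tangent space at $\mu_P$, so they coincide. Thus $F_{P'}=r_{P'}(F_R)=F_R$. ∎

So $\mathcal A(M)$ indexes the $W_M$-orbits in $W\mu$ that are dominant for some chamber. For $R=P^\flat$ write $\mu_R=\mu_P$ and $d_R=\dim Z_R$. Let $m_R$ be the number of components $D'$ of $X$ with $F_R(D')=F_R(D)$, or equivalently with $\mu_{P,D'}=\mu_{P,D}$.

## 3. The character formula

Fix an irreducible algebraic representation $V$ of $G_{\mathbb C}$. For a Borel subgroup $B\supset T_{\mathbb C}$, let $\lambda_B$ be the highest weight and put $\Lambda_B=\lambda_B+\rho_B$. Write $D^G$ for the Weyl discriminant. For regular $\gamma\in T(\mathbb R)$ put
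$$e_B(\gamma)=|D^G(\gamma)|^{1/2}\,\lambda_B(\gamma)\prod_{\alpha>_B0}(1-\alpha(\gamma)^{-1})^{-1}.$$
Locally $e_B$ is an exponential with exponent $\Lambda_B$, and $\sum_Be_B=|D^G|^{1/2}\operatorname{tr}V$. A *normalized* character means a character multiplied by $|D^G|^{1/2}$.

Let $\xi$ be a $G(\mathbb C)$-orbit of pairs consisting of a point of $\check X$ and a Borel subgroup. By [HC], there is a unique discrete series representation of $G^+$ whose normalized character, multiplied by $(-1)^{\dim_{\mathbb C}D}$, equals
$$\sum_{B:\,(h,B)\in\xi}e_B$$
on an elliptic torus with fixed point $h\in D$. Denote this signed normalized character by $\Theta_{\xi,D}$, and extend it by zero to $G(\mathbb R)$. Up to twisting by characters, all discrete series of $G^+$ arise in this way. Those of $G(\mathbb R)$ are induced from them, and give the sums $\sum_D\Theta_{\xi,D}$.

Define $x(\gamma)\in\mathfrak a$ by $\alpha(x(\gamma))=\log|\alpha(\gamma)|$ for all roots $\alpha$. Call $\gamma$ *generic* if it is regular and $x(\gamma)$ lies in an open chamber. Put
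$$\varepsilon_Q(\gamma)=\operatorname{sign}\det(1-\mathrm{Ad}\,\gamma^{-1}\mid\mathfrak n_Q).$$
For $P\in\mathcal P(M)$, let $\omega_i$ generate the edges of the simplicial cone $\mathfrak a_P^+$, and let $\alpha_i$ be the dual basis. With brackets denoting indicator functions, put
$$\psi_P(x,\Lambda)=\prod_i\big([\alpha_i(x)>0]-[\Lambda(\omega_i)>0]\big).$$

**Theorem A.** *For every maximal torus $T$ and every generic $\gamma\in T(\mathbb R)\cap G^+$,*
$$\Theta_{\xi,D}(\gamma)=\sum_{P\in\mathcal P(M)}\ \sum_{B:\,(\mu_P,B)\in\xi}\varepsilon_P(\gamma)\,\psi_P(x(\gamma),\Lambda_B)\,e_B(\gamma).$$

*Proof.* Write $\Theta_{\xi,D}=\sum_Bn(\gamma,B)e_B$. We use three results of Harish-Chandra ([HC]; see also [Kn, Chapters X–XII]). They express analyticity of the numerator, temperedness and the matching condition.

- **(H1)** The function $n(\gamma,B)$ extends to a locally constant function on the set where no real root takes the value $1$.
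- **(H2)** If $\Lambda_B(x(\gamma))>0$, then $n(\gamma,B)=0$.
- **(H3)** Suppose that the only roots equal to $1$ at $\gamma_0$ are the real roots $\pm\alpha$. Let $\gamma_\pm\in T(\mathbb R)$ be near $\gamma_0$, on opposite sides of $\alpha=1$. With the notation of Lemma 2(b), let $\gamma'\in T'(\mathbb R)$ be near $\gamma_0$. Then
$$n(\gamma_+,B)+n(\gamma_-,B)=n(\gamma',cB)+n(\gamma',cs_\alpha B).$$

No signs occur in (H3), because our normalization gives the smooth character $\operatorname{tr}V$ all coefficients equal to $1$.

Let $n'(\gamma,B)$ be the coefficient in the asserted formula. It satisfies (H2). Indeed, if $\psi_P(x,\Lambda)\neq0$, every product $\alpha_i(x)\Lambda(\omega_i)$ is at most zero, and these products sum to $\Lambda(x)$.

Put $\hat\tau_Q(\Lambda)=1$ if $\Lambda$ is positive on every edge of $\mathfrak a_Q^+$, and $0$ otherwise. For $x=x(\gamma)$, let $Q\circ x$ be the chamber containing $a+tx$, where $a\in\mathfrak a_Q^+$ and $t>0$ is small.

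Suppose $Q$ is the face of $P$ spanned by the $\omega_i$ with $i\in I$. Then $Q\circ x=P$ exactly when $\alpha_i(x)>0$ for all $i\notin I$. In that case the roots of $N_P\cap M_Q$ have absolute value greater than $1$ at $\gamma$, so $\varepsilon_Q(\gamma)=\varepsilon_P(\gamma)$. Expanding the product defining $\psi_P$ gives
$$\varepsilon_P(\gamma)\psi_P(x,\Lambda)=\sum_{Q:\,Q\circ x=P}(-1)^{\dim\mathfrak a_Q}\varepsilon_Q(\gamma)\hat\tau_Q(\Lambda).\tag{2}$$
Consequently
$$n'(\gamma,B)=\sum_{Q\in\mathcal F(M)}[(\mu_{Q\circ x},B)\in\xi]\,(-1)^{\dim\mathfrak a_Q}\varepsilon_Q(\gamma)\hat\tau_Q(\Lambda_B).\tag{3}$$

We prove $n=n'$ by induction on $\dim\mathfrak a$. For $\mathfrak a=0$ this is the definition. Otherwise fix $B$ and a connected component $C$ of $T(\mathbb R)\cap G^+$. On $C$, both $n$ and $n'$ depend only on the chamber of $x(\gamma)$.

Cross a wall $Y\subset\mathfrak a$ at a general point $\gamma_0$ of $\{\gamma\in C:x(\gamma)\in Y\}$. Let $\gamma_\pm$ be nearby points on the two sides, and put $x_\pm=x(\gamma_\pm)$. If the face $Q$ is not contained in $Y$, then $Q\circ x_+=Q\circ x_-$. If it is contained in $Y$, these two chambers are adjacent along $Y$.

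*Case 1: $Y$ is not the kernel of a real root positive on $C$.* Then $\gamma_0$ is regular, so $n$ and all the $\varepsilon_Q$ are unchanged. By Lemma 2(a), so are all the $\mu_{Q\circ x}$. Hence $n-n'$ is unchanged.

*Case 2: $Y=\ker\alpha$, with $\alpha$ real and positive on $C$.* Add the expressions (3) at $\gamma_+$ and $\gamma_-$. For a face not contained in $Y$, the sign $\varepsilon_Q$ changes, so its two terms cancel. The remaining faces form $\mathcal F(L)$, with $L$ as in Lemma 2(b).

For these faces $\varepsilon_Q$ is constant near $\gamma_0$ in $L(\mathbb R)$. The forms $\Lambda_B$, $\Lambda_{cB}$ and $\Lambda_{cs_\alpha B}$ agree on $Y$. Finally, $Q\circ x_\pm$ are the two members of $\mathcal P(M)$ contained in $Q\circ x(\gamma')\in\mathcal P(L)$. Lemma 2(b) now shows, face by face, that $n'$ satisfies (H3). By induction $n=n'$ on $T'$, so $n-n'$ changes sign across $Y$.

Thus $|n-n'|$ is constant on the generic part of $C$. Since $\Lambda_B$ is regular and $T$ has a real root, $\Lambda_B$ is nonzero on $\mathfrak a$. Choose a generic $\gamma\in C$ with $\Lambda_B(x(\gamma))>0$. There both coefficients vanish by (H2). ∎

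## 4. The archimedean comparison

### Endoscopic characters

Let $\mathbf G$ be the $K$-group of $G$ [A99, §2]. It is the disjoint union of the twists of $G$ by the classes in the image of $H^1(\mathbb R,G_{\rm der})\to H^1(\mathbb R,G)$. The notations $M$, $W\mu$, $w_T$ and $e_B$ make sense for a maximal torus $T$ in any component.

For regular $\gamma\in T(\mathbb R)$, the map $\gamma_1\mapsto\mathrm{inv}(\gamma,\gamma_1)$ identifies the conjugacy classes in $\mathbf G(\mathbb R)$ stably conjugate to $\gamma$ with the characters of $\hat T^\Gamma/Z(\hat M)^\Gamma$. This finite group is killed by $2$; let $k(M)$ be its order. An elliptic torus gives $k(G)$, and we use the same notation for other groups with an elliptic torus.

Write $\Delta$ for the transfer factor without the discriminant term $\Delta_{IV}$. It extends to $\mathbf G$, and replacing $\gamma$ by $\gamma_1$ multiplies it by $\langle\mathrm{inv}(\gamma,\gamma_1),s\rangle$.

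An element $s\in\hat T^\Gamma$ defines an endoscopic datum $H=H_s$, in which we regard $T$ as a maximal torus. Call $s$ *cuspidal* if $w_T\in W(H_s,T)$. Equivalently, the elliptic tori of $G$ come from $H_s$.

Kottwitz's function $f^H_\infty$ [K90, §7] is stable cuspidal, and is zero unless $s$ is cuspidal. Put
$$\Theta^H(\gamma')=|D^H(\gamma')|^{1/2}\sum_\Pi\operatorname{tr}\Pi(f_\infty^H)\,\Theta_\Pi(\gamma'^{-1}).$$
Here $\Pi$ runs over the discrete series packets of $H(\mathbb R)$, and $\Theta_\Pi$ is the sum of the characters in $\Pi$. We need only Kottwitz's formula for the stable orbital integrals of $f^H_\infty$. By [A89, Theorem 5.1], it says that
$$\Theta^H(\gamma')=\langle\mu_h,s\rangle\,\Delta(\gamma',\gamma)\sum_Be_B(\gamma)\tag{4}$$
whenever $\gamma'$ corresponds to a regular elliptic $\gamma\in G(\mathbb R)$ and $h\in X$ factors through the centralizer of $\gamma$.

For arbitrary $T$ and regular $\gamma\in T(\mathbb R)$, let $\gamma'$ be $\gamma$ regarded in $H_s$, and put
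$$b(s,\gamma)=\Delta(\gamma',\gamma)^{-1}\Theta^{H_s}(\gamma').$$
Set $b(s,\gamma)=0$ for all $s\in\hat T$ that are not cuspidal elements of $\hat T^\Gamma$. Changing the normalization of $\Delta$ or the $L$-embedding multiplies $\Delta$ and $\Theta^H$ by the same function, so $b$ is canonical. For $z\in Z(\hat G)^\Gamma$ we have $b(sz,\gamma)=\langle\mu,z\rangle b(s,\gamma)$.

The sum that arises in the stabilization is
$$A(s,\nu,\gamma)=\frac{k(M)}{k(G)}\sum_{a\in Z(\hat M)^\Gamma/Z(\hat G)^\Gamma}\langle\nu,a\rangle^{-1}\,b(sa,\gamma)\qquad(\nu\in W\mu).$$
It has finitely many nonzero terms, and depends on $\nu$ only through its $W_M$-orbit.

### Truncated cohomology

Let $H^*(\mathfrak n_Q,V)_{>0}$ be the part of the Lie algebra cohomology whose $\mathfrak a_Q$-weights $\chi$ satisfy $\hat\tau_Q(\chi+\rho_Q)=1$. Write $\delta_Q$ for the modulus character and $D^{M_Q}_M=D^{M_Q}/D^M$. With alternating traces, put
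$$t_Q(\gamma)=|D^{M_Q}_M(\gamma)|^{1/2}\,\delta_Q(\gamma)^{1/2}\operatorname{tr}\big(\gamma\mid H^*(\mathfrak n_Q,V)_{>0}\big),$$
$$L_{M,R}(\gamma)=\sum_{Q\in\mathcal F(M),\ Q\subset R}(-1)^{\dim\mathfrak a-\dim\mathfrak a_Q}\,t_Q(\gamma).$$
These functions are continuous on $T(\mathbb R)$.

The character of $H^*(\mathfrak n_Q,V)$ is $\det(1-\mathrm{Ad}\,\gamma^{-1}\mid\mathfrak n_Q)\operatorname{tr}V(\gamma)$. On inserting Weyl's formula, the term indexed by $B$ has $\mathfrak a_Q$-weight $\Lambda_B-\rho_Q$. Hence
$$|D^M|^{1/2}\,t_Q=\varepsilon_Q\sum_B\hat\tau_Q(\Lambda_B)\,e_B.\tag{5}$$
Finally, put $c_P(\gamma)=\varepsilon_P(\gamma)\sum_B\psi_P(x(\gamma),\Lambda_B)e_B(\gamma)$.

**Theorem B.** *Let $T$ be a maximal torus in $\mathbf G$, let $s\in\hat T^\Gamma$, and let $\gamma\in T(\mathbb R)$ be regular.*

(a) *If $T\subset G$, $s$ is cuspidal and $\gamma$ is generic, then*
$$b(s,\gamma)=[\gamma\in G^+]\sum_{P\in\mathcal P(M)}\langle\mu_P,s\rangle\,c_P(\gamma).$$

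(b) *$A(s,\nu,\gamma)=0$ unless $\gamma$ is stably conjugate to an element of $G^+$ and $\nu$ is $P$-dominant for some $P\in\mathcal P(M)$.*

(c) *Let $\gamma\in G^+$ and $R\in\mathcal A(M)$. If $|\alpha(\gamma)|<1$ for all roots $\alpha$ of $N_R$, then*
$$A(s,\mu_R,\gamma)=(-1)^{\dim\mathfrak a}\,m_R\,\langle\mu_R,s\rangle\,|D^M(\gamma)|^{1/2}\,L_{M,R}(\gamma).$$

*Proof.* **Step 1: lifting to $\mathbf G$.** Choose unitary $L$-embeddings, so that we may assume $\Delta^{-1}=\bar\Delta$. Locally on each torus, $\Delta$ is an exponential whose exponent is a fixed character of $\mathrm{Lie}\,H$. We absorb this shift when speaking of exponents and infinitesimal characters for $H$.

Fix an elliptic torus $T_e\subset G$ and a Borel subgroup $B_e\supset T_{e,\mathbb C}$. Put $S=\hat T_e^\Gamma$. For $s\in S$, (4) shows that the constituents of $\Theta^{H_s}$ have infinitesimal characters contained in $W\Lambda_{B_e}$. Let $\Theta_s$ be the part with infinitesimal character $W(H_s)\Lambda_{B_e}$, and put
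$$E_s(\gamma)=\sum_{\gamma'}\Delta(\gamma',\gamma)^{-1}\Theta_s(\gamma').$$
The sum is over the stable classes in $H_s(\mathbb R)$ corresponding to $\gamma$.

By Shelstad's theorem [S2], a stable discrete series character of $H_s$ with $G$-regular infinitesimal character lifts to a linear combination of discrete series characters. Apply this to $\bar\Theta_s$ and conjugate. It follows that $E_s$ is a linear combination of normalized discrete series characters on each component of $\mathbf G$. Such combinations are determined by their elliptic values.

Given $(T,B)$, let $j_B:T_{e,\mathbb C}\to T_{\mathbb C}$ be the inner isomorphism carrying $B_e$ to $B$. We claim that on $T$
$$\text{the $e_B$-coefficient of }E_s\ =\ \text{the $e_B$-coefficient of }b(j_Bs,\cdot).\tag{6}$$

The classes $\gamma'$ correspond to the Galois-stable $W(H_s)$-orbits of elements $j^{-1}(\gamma)$, where $j:T_{e,\mathbb C}\to T_{\mathbb C}$ is inner. Such an orbit is Galois-stable exactly when $j^{-1}w_Tj\in W(H_s)$, that is, when $js$ is a cuspidal element of $\hat T^\Gamma$. Its term in $E_s$ has exponents in $jW(H_s)\Lambda_{B_e}$. Since $\Lambda_{B_e}$ is regular, $\Lambda_B$ can occur only for the coset $j_BW(H_s)$. For that coset, $\Theta_s$ supplies the entire $\Lambda_B$-term of $\Theta^{H_s}$. This proves (6).

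Every cuspidal element of $\hat T^\Gamma$ is fixed by both $\sigma$ and $w_T$, so it lies in $j_BS$.

**Step 2: elliptic values.** Let $h\in D$ be fixed by $T_e$. For an orbit $\xi$, put $\xi(s)=\langle\nu,s\rangle$, where $\nu\in X_*(T_e)$ is determined by $(\nu,B_e)\in\xi$. By (4) and (6),
$$E_s=\sum_\xi\xi(s)\,\Theta_{\xi,D}$$
on $T_e(\mathbb R)$, hence on $G^+$. Both sides vanish on the rest of $G(\mathbb R)$. Take $e_B$-coefficients on $T$ and use Theorem A and (6). This proves (a).

Now put
$$\Psi_\xi=k(G)^{-1}\sum_{s\in S/Z(\hat G)^\Gamma}\xi(s)^{-1}E_s.$$
Let $\gamma_1\in\mathbf G(\mathbb R)$ be stably conjugate to a regular $\gamma\in T_e(\mathbb R)$, and identify their centralizers. By Tate–Nakayama duality, view $u=\mathrm{inv}(\gamma,\gamma_1)$ in $X_*(T_e)_\Gamma=X^*(S)$. Given $B$, choose $w\in W$ with $(w^{-1}\mu_h,B)\in\xi$. By (4), (6) and orthogonality, the $e_B$-coefficient of $\Psi_\xi$ at $\gamma_1$ is
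$$[\,u=w^{-1}\mu_h-\mu_h\ \text{ in }X_*(T_e)_\Gamma\,].$$

We interpret this condition as in [K90, §5]. Represent $w$ by an element $n$ of the compact form of $G_{\rm der}$ defined by $h$. Then $\sigma(n)=\mathrm{Int}(\mu_h(-1))n$, so
$$n^{-1}\sigma(n)=(w^{-1}\mu_h-\mu_h)(-1).$$
Thus the class $w^{-1}\mu_h-\mu_h\in H^1(\mathbb R,T_e)$ becomes trivial in $H^1(\mathbb R,G)$. It is itself trivial exactly when $w$ has a real representative.

The real Weyl orbit of $h$ consists of one point from each component of $X$. It follows that
$$\Psi_\xi=\sum_D\Theta_{\xi,D}\ \text{ on }G(\mathbb R),\qquad\Psi_\xi=0\ \text{ on the other components of }\mathbf G(\mathbb R).$$

Fix $T$ and $\nu\in W\mu$. For each $B$, take the $e_B$-coefficient of this identity, with $\xi$ the orbit of $(\nu,B)$. Multiply by $e_B$ and sum over $B$. For generic $\gamma$, Theorem A and (6) give
$$\frac1{k(G)}\sum_{s\in\hat T^\Gamma/Z(\hat G)^\Gamma}\langle\nu,s\rangle^{-1}b(s,\gamma)=[\gamma\in G^+]\sum_{(D,P):\,\mu_{P,D}=\nu}c_P(\gamma).\tag{7}$$

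**Step 3: isolating a coset.** By continuity, it suffices to prove (b) and (c) for generic $\gamma$. Apply (7) to each class $\gamma_1$ in the stable class of $\gamma$, transporting $\nu$ to a cocharacter $\nu_1$ of its centralizer. Multiply by $\langle\mathrm{inv}(\gamma,\gamma_1),s\rangle$ and sum. Orthogonality on $\hat T^\Gamma/Z(\hat M)^\Gamma$ gives
$$\langle\nu,s\rangle^{-1}A(s,\nu,\gamma)=\sum_{\gamma_1\in G^+}\langle\mathrm{inv}(\gamma,\gamma_1),s\rangle\sum_{(D',P):\,\mu_{P,D'}=\nu_1}c_P(\gamma_1).\tag{8}$$
The outer sum is over $G(\mathbb R)$-conjugacy classes. Since $\mu_{P,D'}$ is $P$-dominant, (b) follows.

For (c), take $\nu=\mu_R$, and let $W_{\mathbb R}=W(M(\mathbb R),T)$. The classes in (8) are represented by $w\gamma$ with $w\in W_{\mathbb R}\backslash W_M$ [S1, §2], and then $\nu_1=w\nu$.

Suppose that $\mu_{P,D'}=w\nu$. Lemma 3 gives $P\subset R$. The normalizer of $T$ in $M(\mathbb R)$ acts transitively on $\pi_0(X)$, because $M(\mathbb R)$ meets every component of $G(\mathbb R)$ and the elliptic tori of $M$ are $M(\mathbb R)^0$-conjugate. Hence $\mu_{P,D'}\in W_{\mathbb R}\nu$, and Lemma 2(c) gives $w\in W_{\mathbb R}$.

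So only $\gamma_1=\gamma$ contributes, and the right side of (8) is $m_R\sum_{P\subset R}c_P(\gamma)$.

Under the hypothesis of (c), we have $Q\circ x\subset R$ if and only if $Q\subset R$. Indeed, suppose that $P=Q\circ x\subset R$. The roots of $N_P\cap M_Q$ are positive on $x$, so none is a root of $N_R$. Thus $Q\subset R$. The converse is clear. Equations (2) and (5) now give
$$\sum_{P\subset R}c_P=(-1)^{\dim\mathfrak a}|D^M|^{1/2}L_{M,R}.\qquad∎$$

**Example.** Take the identity component of the split torus of $\mathrm{GSp}_4$, with $x_1>x_2>0$ and infinitesimal character $(a,b)$, $a>b>0$. The exponents that occur in $\sum_{P:\mu_P=\nu}c_P$ are $(-a,-b)$, $(-b,-a)$ and $(-a,b)$. Their coefficients are $(1,1,2)$ for $\nu=\pm(\frac12,\frac12)$, and $(-1,1,0)$ for $\nu=\pm(\frac12,-\frac12)$. The sum over the four $\nu$ is $(0,4,4)$, the stable constants of $C_2$. The signed sum in (a) is $(4,0,4)$, the stable constants of the endoscopic root system $A_1\times A_1$.

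## 5. Stabilization

Now let $(G,X)$ be a Shimura datum satisfying $(*)$, of dimension $d$. Write $\Gamma$ for the absolute Galois group of $\mathbb Q$, and $\Gamma_v$ for its decomposition groups.

Fix $V$, a prime $p$ with a hyperspecial subgroup, a place $\mathfrak p\mid p$ of the reflex field, and $f^p\in C_c^\infty(G(\mathbb A_f^p))$. Let $r$ be a multiple of the residue degree of $\mathfrak p$, and let $F/\mathbb Q_p$ be unramified of degree $r$. Let $\phi^G_\mu$ be the characteristic function of $G(\mathcal O_F)\mu(p)^{-1}G(\mathcal O_F)$.

We use the conventions and measures of [K90] and [M1]. Write $\tau$ for Tamagawa numbers, $e$ for Kottwitz signs, $f_M$ for normalized constant terms, and $\tilde\Delta=\Delta\Delta_{IV}$. Put $n_M^G=|N_G(M)(\mathbb Q)/M(\mathbb Q)|$.

Let $A_M$ be the $\mathbb Q$-split centre of a Levi subgroup $M$. Call $M$ *cuspidal* if it has a real maximal torus $T$ with $T/A_M$ anisotropic. Elements of such tori are called *$\mathbb R$-elliptic*. For cuspidal $M$, every member of $\mathcal F(M)$ is defined over $\mathbb Q$.

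If $I$ is the connected centralizer of an $\mathbb R$-elliptic element of $M$, put
$$\bar v(I)=e(\bar I)\operatorname{vol}\big(\bar I(\mathbb R)/A_M(\mathbb R)^0\big),$$
where $\bar I$ is the real inner form that is compact modulo the centre.

### The stable side

Kottwitz's functions are $f^H=f^{H,p}f^H_pf^H_\infty$. The function $f^{H,p}$ is a transfer of $f^p$, and $f^H_p$ is a twisted transfer of $\phi^G_\mu$. At $(G,H)$-regular semisimple elements they satisfy
$$\begin{aligned}SO_{\gamma'}(f^{H,p})&=\sum_\gamma\tilde\Delta^p(\gamma',\gamma)\,e(\gamma)\,O_\gamma(f^p),\\ SO_{\gamma'}(f^H_p)&=\tilde\Delta_p(\gamma',\gamma_0)\sum_\delta\langle\beta_p(\gamma_0;\delta),s\rangle\,e(\delta)\,TO_\delta(\phi_\mu^G).\end{aligned}\tag{9}$$
Here $\gamma_0$ corresponds to $\gamma'$, and $\delta$ runs over the twisted conjugacy classes with stable norm $\gamma_0$. For the invariant $\beta_p$ and the existence of these transfers, see [K90, §§2, 7], Kottwitz's appendix to [M1], and [KSZ, §7]. These local results apply equally to Levi subgroups.

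We use the form of $ST^H$ given in [M1, §5.4] and [Z]; its relation to Arthur's stable trace formula is treated in [Pe]. It is the sum $\sum_{M'}(n^H_{M'})^{-1}ST^H_{M'}$ over conjugacy classes of cuspidal Levi subgroups, where
$$ST^H_{M'}(f^H)=\tau(M')\sum_{\gamma'}\bar\iota(\gamma')^{-1}\,SO_{\gamma'}\big((f^{H,p}f_p^H)_{M'}\big)\,S\Phi^H_{M'}(\gamma'),$$
$$S\Phi^H_{M'}(\gamma')=(-1)^{\dim A_{M'}/A_H}\,\frac{k(M')}{k(H)}\,\bar v(M'_{\gamma'})^{-1}\,\big(|D^{M'}|^{-1/2}\Theta^H\big)(\gamma').$$
Here $\gamma'$ runs over the $\mathbb R$-elliptic stable classes in $M'(\mathbb Q)$, and $\bar\iota(\gamma')$ counts the rational components of its centralizer. The last factor extends continuously to singular elements [A89, §4], [GKM, §4].

### The boundary terms

Let $M$ be cuspidal and $R\in\mathcal A(M)$. At $p$, take $M$ in good position with respect to the hyperspecial subgroup. Consider triples $(\gamma_0;\gamma,\delta)$ as follows:

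- $\gamma_0\in M(\mathbb Q)\cap G^+$ represents an $\mathbb R$-elliptic stable class, with centralizer $I_0$ in $M$;
- $\gamma\in M(\mathbb A^p_f)$ represents a conjugacy class locally stably conjugate to $\gamma_0$;
- $\delta\in M(F)$ represents a twisted conjugacy class with stable norm $\gamma_0$ and invariant $-\mu_R$ in $\pi_1(M)_{\Gamma_p}$.

Define the character $\alpha(\gamma_0;\gamma,\delta)$ of Kottwitz's group $\mathfrak K(I_0/\mathbb Q)$ as in [K90, §2], with one change. Its archimedean factor is the restriction to $Z(\hat I_0)$ of $\mu_R\in X_*(T)$, for an elliptic torus $T\ni\gamma_0$ of $M_{\mathbb R}$. The theorem below holds for any choices of $\gamma_0$, $T$ and $D$. Put
$$\mathrm{Tr}_{M,R}=m_R\,p^{r(d-d_R)/2}\sum_{\alpha(\gamma_0;\gamma,\delta)=1}\frac{\tau(M)\,|\mathfrak K(I_0/\mathbb Q)|\,e(\gamma)e(\delta)}{\bar v(I_0)}\;O_\gamma(f_M^p)\,TO_\delta(\phi^M_{\mu_R})\,L_{M,R}(\gamma_0).$$
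For $M=R=G$ this is Kottwitz's point-counting expression [K90, §4]. We show in §6 that the other terms specialize to Morel's boundary terms.

**Theorem C.** *Let $(G,X)$ be any Shimura datum satisfying $(*)$. For all $r$ sufficiently large in terms of $f^p$,*
$$\sum_H\iota(G,H)\,ST^H(f^H)=\sum_M(n^G_M)^{-1}\sum_{R\in\mathcal A(M)}\mathrm{Tr}_{M,R},$$
*where $M$ runs over the conjugacy classes of cuspidal Levi subgroups of $G$.*

*Proof.* **Step 1: rearrangement.** Let $G^*$ be the quasi-split inner form. Arthur's rearrangement lemma [A02, Lemma 10.2] writes the left side as
$$\sum_{M^*}(n_{M^*}^{G^*})^{-1}\sum_{M'}\iota(M^*,M')\sum_{a\in\hat A}\iota_a\,ST^{H_a}_{M'}(f^{H_a}).\tag{10}$$
Here $M^*$ runs over the classes of Levi subgroups of $G^*$, with dual group $\hat M$, and $(M',s)$ runs over their elliptic endoscopic data. We choose $s$ in $Z(\hat M')^{\Gamma_v}Z(\hat G)$ for every $v$.

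The group $\hat A$ is $Z(\hat M)^\Gamma/Z(\hat G)^\Gamma$. The datum $H_a$ has semisimple element $sa$ and Levi subgroup $M'$. Its coefficient is
$$\iota_a=\frac{|Z(\hat M')^\Gamma/Z(\hat M)^\Gamma|}{|Z(\hat H_a)^\Gamma/Z(\hat G)^\Gamma|},$$
taken to be zero if $H_a$ is not elliptic.

Only cuspidal $M'$ contribute, and then $M^*$ is cuspidal. Now $\hat A=(Z(\hat M)/Z(\hat G))^\Gamma$ is a torus of dimension $\dim A_{M^*}/A_G$. By cuspidality and $(*)$, it does not change when $\Gamma$ is replaced by $\Gamma_\infty$.

The map $Z(\hat H_a)^\Gamma/Z(\hat G)^\Gamma\to Z(\hat M')^\Gamma/Z(\hat M)^\Gamma$ is surjective. Its kernel consists of the elements of $\hat A$ killed by all roots of $\hat H_a$. The same description holds over $\mathbb R$, so $\iota_a$ can be computed there. If $f^{H_a}_\infty\neq0$, then $H_a$ is elliptic over $\mathbb R$, hence over $\mathbb Q$, and we obtain
$$\iota_a\,\frac{k(M')}{k(H_a)}=\frac{k(M)}{k(G)}.\tag{11}$$

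**Step 2: transferring the Levi subgroup.** Fix $(M^*,M')$ for which some term in (10) is nonzero. By the definition of transfer, $M^*$ comes from $G$ at every finite place.

Let $\zeta_v$ be the character of $Z(\hat G_{\rm sc})^{\Gamma_v}$ attached to the inner form $G_{\mathbb Q_v}$. Let $\hat M_{\rm sc}$ be the preimage of $\hat M$ in $\hat G_{\rm sc}$. By [A99, §2], $M^*$ comes from the local $K$-group exactly when $\zeta_v$ is trivial on
$$Z(\hat G_{\rm sc})\cap\big(Z(\hat M_{\rm sc})^{\Gamma_v}\big)^0.$$
By cuspidality, the group at $\infty$ is fixed by $\Gamma$ and is contained in the groups at all other places. The product formula $\prod_v\zeta_v=1$ therefore shows that $M^*$ comes from a component of the real $K$-group.

Choose such a component, taking $G_{\mathbb R}$ whenever possible. Since $H^1(\mathbb Q,G_{\rm der})=H^1(\mathbb R,G_{\rm der})$, it is the real form of a twist $G_1$ of $G$ that is trivial at all finite places. By the Hasse principle for parabolic subgroups, $M^*$ comes from a Levi subgroup $M$ of $G_1$. The transfer factors, extended to $G_1$, still satisfy the product formula [A02, §4].

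A torus that transfers locally everywhere and is elliptic at one place transfers globally [K92, §14]. By weak approximation, some $\mathbb R$-elliptic maximal $\mathbb Q$-torus of $M'$ therefore transfers to $M$.

Fix local transfer factors for $(M,M')$ satisfying the product formula. Normalize the factors $\Delta_v$ for $(G_1,H_a)$ to restrict to them [MW, I.3]. Evaluation on the torus just found shows that these also satisfy the product formula. Strictly speaking, the restrictions agree up to an automorphic character of $M'$, which records the choice of $L$-embeddings. It multiplies each local term below by its local value at $\gamma'$. These values have product $1$ for $\gamma'\in M'(\mathbb Q)$, so we suppress them.

**Step 3: the finite places.** Transfer commutes with constant terms [MW, I.3]. Hence $(f^{H_a,p})_{M'}$ is a transfer $f^{M',p}$ of $f^p_M$. Its stable orbital integrals do not depend on $a$.

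Since $\mu$ is minuscule, the Satake transform of $\phi^G_\mu$ is $p^{rd/2}$ times a Weyl orbit sum. Therefore
$$(\phi_\mu^G)_M=\sum_\nu p^{r(d-d_\nu)/2}\,\phi^M_\nu.$$
Here $\nu$ runs over the $W_M$-orbits in $W\mu$ defined over $F$, and $d_\nu$ is the dimension of the flag variety of $(M,\nu)$. The orbits of the $\mu_R$ occur, because $R$ is rational.

Let $f^{M'}_{p,\nu}$ be the twisted transfer of $\phi^M_\nu$ for $(M',s)$. If the twisted class of $\delta$ meets the support of $\phi_\nu^M$, then $\beta_p(\gamma_0;\delta)$ restricts to $-\nu$ on $Z(\hat M)^{\Gamma_p}$. Thus
$$\langle\beta_p(\gamma_0;\delta),sa\rangle=\langle\nu,a\rangle^{-1}\langle\beta_p(\gamma_0;\delta),s\rangle.$$
Apply parabolic descent to the orbital and twisted orbital integrals in (9). It shows that $(f^{H_a}_p)_{M'}$ and
$$\sum_\nu p^{r(d-d_\nu)/2}\,\langle\nu,a\rangle^{-1}f^{M'}_{p,\nu}$$
have the same stable orbital integrals at $G$-regular elements, and hence at all semisimple elements.

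The sum over $a$ in (10) is therefore
$$\tau(M')\sum_\nu p^{r(d-d_\nu)/2}\sum_{\gamma'}\bar\iota(\gamma')^{-1}\,SO_{\gamma'}\big(f^{M',p}f^{M'}_{p,\nu}\big)\,U_\nu(\gamma'),\tag{12}$$
where
$$U_\nu(\gamma')=\sum_a\iota_a\,\langle\nu,a\rangle^{-1}S\Phi^{H_a}_{M'}(\gamma').$$

Suppose that the stable orbital integral in (12) is nonzero. For each rational character $\chi$ of $M$ we have $|\chi(\gamma')|_p=p^{r\langle\chi,\nu\rangle}$. The product of the absolute values at the other finite places lies in a finite set determined by $f^p$.

Let $\gamma_\infty\in M(\mathbb R)$ be an elliptic image of $\gamma'$. For $\nu=\mu_R$, the product formula gives
$$x(\gamma_\infty)=-r(\log p)\,\bar\mu_R+O(1).$$
Since $\bar\mu_R\in\mathfrak a_R^+$, the inequalities in Theorem B(c) hold once $r$ is large.

**Step 4: the real place.** Write $s=s_\infty z$, with $s_\infty$ fixed by $\Gamma_\infty$ and $z\in Z(\hat G)$. The factor $z$ multiplies both (4) and $\langle\mu_R,s_\infty\rangle$ by $\langle\mu,z\rangle$, so Theorem B applies to $s$. For $G$-regular elliptic $\gamma'\in M'(\mathbb R)$, (11) gives
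$$\bar v(M'_{\gamma'})\,U_\nu(\gamma')=(-1)^{\dim\mathfrak a}\,|D^{M'}(\gamma')|^{-1/2}\,\Delta_\infty(\gamma',\gamma_\infty)\,A(s,\nu,\gamma_\infty).$$
The left side is continuous on the whole elliptic torus.

If $M^*$ does not come from $G_{\mathbb R}$, it vanishes by Theorem B(b). So we may assume that $G_1=G$. By Theorem B(b) and Lemma 3, only the orbits $\nu=\mu_R$ with $R\in\mathcal A(M)$ survive. For these, in the open region of Theorem B(c),
$$\bar v(M'_{\gamma'})\,U_{\mu_R}(\gamma')=[\gamma_\infty\in G^+]\;m_R\,\langle\mu_R,s\rangle\,\tilde\Delta^{M}_\infty(\gamma',\gamma_\infty)\,L_{M,R}(\gamma_\infty),\tag{13}$$
where $\tilde\Delta^M$ is the full transfer factor for $(M,M')$.

By continuity, (13) also holds at $(M,M')$-regular elements. At the remaining elements the left side is zero, because $\Delta_\infty$ is locally bounded and $|D^M/D^{M'}|^{1/2}$ tends to zero.

**Step 5: summation.** Only $(M,M')$-regular $\gamma'$ remain in (12). They have $\bar\iota(\gamma')=1$, since $M_{\rm der}$ is simply connected. Each contributing $\gamma'$ corresponds to some $\gamma_0\in M(\mathbb Q)$: apply the torus argument of Step 2 inside $M'_{\gamma'}$. We may take $\gamma_\infty=\gamma_0$, and then $\bar v(M'_{\gamma'})=\bar v(I_0)$.

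We have $\iota(M,M')\tau(M')=\tau(M)/\lambda(M')$, where $\lambda(M')$ is the order of the outer automorphism group of the datum. By [K86a, Lemma 9.7], each pair $(\gamma_0,\kappa)$ with $\kappa\in\mathfrak K(I_0/\mathbb Q)$ arises from one datum $M'$ and exactly $\lambda(M')$ stable classes $\gamma'$. The weighted sum over $(M',\gamma')$ thus becomes $\tau(M)\sum_{\gamma_0}\sum_\kappa$.

Insert (13) and the identities (9) for $M$. By the product formula for transfer factors, the transfer factors and local pairings multiply to $\langle\alpha(\gamma_0;\gamma,\delta),\kappa\rangle$, as in [K90, §7]. The sum over $\kappa$ equals $|\mathfrak K(I_0/\mathbb Q)|$ if $\alpha(\gamma_0;\gamma,\delta)=1$, and is zero otherwise. The result is $\mathrm{Tr}_{M,R}$. Since $n^{G^*}_{M^*}=n_M^G$, the theorem follows. ∎

## 6. Intersection cohomology

We recall the setting of Morel's fixed point formula [M1, Theorem 1.7.1]:

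- The group $G^{\rm ad}$ is simple, and $(G,X)$ is of PEL type A or C.
- The condition of [M1, §1.1] holds. In particular, for each maximal parabolic $R$ one has $M_R=L_R\times G_R$. The group $G_R$ carries Pink's boundary datum $X_R$, and $L_R(\mathbb R)$ acts trivially on $X_R$.
- Each boundary datum is of PEL type A or C, or its group is a torus.

The second condition holds for the inner forms of symplectic and unitary similitude groups over $\mathbb Q$ [M1, §1.1].

**Corollary D.** *In this setting, fix a neat level, a Hecke operator and the coefficient system $V$. Then (1) holds for all but finitely many $p$ and all sufficiently large $r$.*

*Proof.* Morel's theorem expresses the left side of (1) as $\mathrm{Tr}_{G,G}$ plus boundary terms. These are indexed by a proper standard parabolic $Q$, with Hermitian factor $G_R$, and a class of cuspidal Levi subgroups $M=L\times G_R$ of $M_Q$. The term is
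$$\frac{m_Q(-1)^{\dim A_M/A_{M_Q}}}{n_M^{M_Q}}\sum_{\gamma_L}\sum_{(\gamma_0;\gamma,\delta)}\chi(L_{\gamma_L})\,c(\gamma_0;\gamma,\delta)\,O_{\gamma_L\gamma}(f^p_M)\,O_{\gamma_L}(1_{L(\mathbb Z_p)})\,\delta_{Q,p}^{1/2}(\gamma_0)\,TO_\delta(\phi^{G_R}_\mu)\,t_Q(\gamma_L\gamma_0).$$
Here $\gamma_L$ runs over the $\mathbb R$-elliptic classes of $L(\mathbb Q)$. The triples are Kottwitz triples for $G_R$ with trivial invariant, and $c$ is Kottwitz's coefficient. The factor $\chi$ is the Euler characteristic of [GKM, 7.10]. If $G_R$ is a torus, then $m_Q=|X_R|$ and $\gamma_0$ must act trivially on $X_R$. Otherwise $m_Q=1$. See also [M2, §1.2].

We identify this expression with the right side of Theorem C.

*Indices.* The Hodge cocharacter of a point of $X_R$ is conjugate to $\mu$ and has weights $0,1$ on $\mathfrak n_R$. Its sum with its complex conjugate is central in $M_R$ and positive on $\mathfrak n_R$ [Pi, §3]. It follows that $\mu_R$ is such a cocharacter, and factors through $G_R$.

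It also follows that, for $M\neq G$, the set $\mathcal A(M)$ consists of the maximal parabolics $R\supset M$ with $G_R\subset M$. The $Q\in\mathcal F(M)$ contained in $R$ are those subordinate to $R$. Both formulas therefore sum over the conjugacy classes of the same pairs $(M,Q)$, each with weight $(n_M^{M_Q})^{-1}$.

*Constants.* Pink's space $X_R$ is the set of pairs $(D',y)$ with $y\in F_R(D')$. Hence $m_Q=m_R$, and Morel's condition on $\gamma_0$ is the condition $\gamma_L\gamma_0\in G^+$. We have $\langle2\rho_R,\mu_R\rangle=d-d_R$. This identifies her truncation at the codimensions of the strata with our truncation $>0$. It also gives $\delta_{Q,p}^{1/2}(\gamma_0)=p^{r(d-d_R)/2}$ on the support of the sum.

*Triples.* A triple for $M$ is a pair of triples, one for $G_R$ and one for $L$ with trivial cocharacter. For $G_R$, our coefficient equals $c(\gamma_0;\gamma,\delta)$ by [K90, §4].

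For $L$, base change for unit elements [K86b] matches the contributing $\delta$ with conjugacy classes $\gamma_p\in L(\mathbb Q_p)$. It preserves centralizers and local invariants, and gives $TO_\delta(1_{L(\mathcal O_F)})=O_{\gamma_p}(1_{L(\mathbb Z_p)})$. By [K86a, §§6, 9], the invariant of the triple vanishes exactly when the adelic class $(\gamma,\gamma_p,\gamma_0)$ contains a rational element. It then contains $\tau(L)|\mathfrak K(I_0/\mathbb Q)|/\tau(I_0)$ rational classes.

By Lemma 2(c), the whole Weyl group of an elliptic torus $T_L$ of $L_{\mathbb R}$ is real. So each elliptic stable class in $L(\mathbb R)$ is a single conjugacy class, and every $\gamma_L$ is counted once. For the same reason, $\ker(H^1(\mathbb R,T_L)\to H^1(\mathbb R,I))$ is trivial for $I=L_{\gamma_L}$. The formula of [GKM, 7.10] thus reads
$$\chi(I)=\frac{(-1)^{q(I)}\,\tau(I)}{\operatorname{vol}(\bar I(\mathbb R)/A_L(\mathbb R)^0)}=\frac{\tau(I)\,e(\gamma)e(\gamma_p)}{\bar v(I)}.$$
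Here $q(I)$ is half the dimension of the symmetric space, and the second equality is the product formula for Kottwitz signs. Our sum over triples for $L$ is therefore Morel's sum over $\gamma_L$.

Thus Morel's formula is the right side of Theorem C, and (1) follows. ∎
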